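\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\gA{{\mathfrak A}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\disc{{\mathbb D}}
\def\Diff{{\mathrm{Diff}}}
\def\Exp{{\mathrm{Exp}}}
\def\Ad{{\mathrm{Ad}}\,}
\def\Tr{{\mathrm{Tr}}}
\def\lan{\langle}
\def\ran{\rangle}
\def\de{\partial}

\title{{\bf Complete rationality of local conformal nets\\
and uniqueness of the moonshine net}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the vertex operator algebra of a completely rational
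local conformal net is $C_2$-cofinite. More precisely, if the vertex
operator algebra of a net of central charge $c$ is not
$C_2$-cofinite, then every real number $h>(c-1)/24$ is the lowest
weight of an irreducible sector. Together with recent results on
vertex operator algebras, this shows that complete rationality of a
net is equivalent to strong rationality of its vertex operator
algebra, and also to countability of its set of irreducible sectors.
It follows that all completely rational nets have modular characters,
and that the moonshine net is the only holomorphic net of central
charge 24 without vectors of weight one. The main tool is an analysis
of ground states for the translations of the real line.
\end{abstract}

\section{Introduction}

A unitary chiral conformal field theory can be described by a local
conformal net or by a unitary vertex operator algebra, and each
description has its own finiteness condition. For nets it is complete
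rationality \cite{KLM}, which asks for finiteness of a Jones index.
For vertex operator algebras it is strong rationality, which asks for
semisimplicity of modules and for Zhu's $C_2$-cofiniteness \cite{Z}.

Kawahigashi and Longo \cite{KL} compared the two theories in the
framed case. They constructed a net $\A^\natural$ corresponding to the
moonshine vertex operator algebra $V^\natural$ of \cite{FLM}. They
showed that it is holomorphic of central charge 24, that its character
is the $J$-function, and that its automorphism group is the Monster.
Their arguments depend on the presence of 48 commuting Virasoro
subnets of central charge $1/2$. The purpose of this paper is to
remove such assumptions. Theorem \ref{moon} says that {\sl every}
holomorphic net of central charge 24 without vectors of weight one is
isomorphic to $\A^\natural$, and so has the Monster as its
automorphism group. This was conjectured by Xu; see
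\cite[Section 9]{K}. We derive it from Theorem \ref{main}, which says
that the two finiteness conditions agree for arbitrary nets, as
conjectured in \cite{K}. We also obtain the modularity conjecture of
Gabbiani and Fr\"ohlich \cite{GF}, of which \cite{KL} verified some
framed cases.

Much of the comparison has been completed since \cite{KL}. Carpi,
Kawahigashi, Longo and Weiner \cite{CKLW} attached a net to each
strongly local vertex operator algebra, and a proof that all simple
unitary ones are strongly local is given in \cite{WY}. Henriques and
Tener \cite{HT1,HT2} attached a unitary vertex operator algebra to
each net. The preprint \cite{OA} shows that a strongly rational
unitary vertex operator algebra gives a completely rational net with
the same representation category. Dong, Ren, Xu and Zhu \cite{DRXZ}
showed that rationality and $C_2$-cofiniteness are equivalent in the
unitary case, and \cite{U} proves uniqueness of $V^\natural$ among
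strongly rational vertex operator algebras. To apply the last three
results to a given completely rational net, one must first know that
its vertex operator algebra is $C_2$-cofinite. As far as we know, this
has been open even for holomorphic nets. The difficulty is that
sectors see only unitary modules, whereas the criteria in \cite{DRXZ}
concern all modules.

We prove a stronger statement. If the vertex operator algebra of a net
is not $C_2$-cofinite, then every $h>(c-1)/24$ is the lowest weight of
an irreducible sector. The closest earlier result for nets is the
dichotomy of Longo and Xu \cite{LX}: a split net all of whose
irreducible sectors have conjugates is either completely rational or
has uncountably many irreducible sectors. Theorem \ref{main} removes
the assumption on conjugates and locates a half-line of lowest
weights.

The proof has two steps. In Section \ref{limit} we take vectors of
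large weight $N$ orthogonal to $C_2(V)$ and magnify an arc of length
about $N^{-1/2}$. The limit is a ground state of the net on the real
line, different from the vacuum. (High weight parts of $V/C_2(V)$ are
also used in \cite{DRXZ}, to build approximate functionals on Zhu's
algebra.) In Sections \ref{bounds} and \ref{sectors} we show that any
pure ground state can be wrapped around a circle of any radius. Unless
the state is the vacuum, the lowest weight of the resulting
representation varies with the radius. The M\"obius covariant net
which we attach to a ground state is that of Guido, Longo and
Wiesbrock \cite{GLW}. Tanimoto studied it for the current and
Virasoro nets in \cite{T2}, and considered uniqueness of ground states
for loop groups in \cite{T1}. The idea of turning translation
invariant states into sectors appears in the work of Camassa, Longo,
Tanimoto and Weiner on KMS states \cite{CLTW}.

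Sections \ref{limit}--\ref{sectors} use only \cite{HT1,HT2} and
standard results. The preprints \cite{DRXZ,OA,U} enter in Section
\ref{final}, where their results are stated and used without being
reproved. We refer to \cite{CKLW} for the definitions of local
conformal nets and unitary vertex operator algebras.

\section{Preliminaries on nets and their vertex operator algebras}

Throughout, $\A$ is an irreducible, diffeomorphism covariant local net
on $S^1$, with Hilbert space $H\ne\C\Omega$, vacuum vector $\Omega$,
central charge $c$, and projective representation $U$ of
$\Diff(S^1)$. Inner products are linear in the second variable. The
net is additive, Haag dual and split \cite{MTW}, and its local
algebras are type III factors.

We put $z=(1+ix)/(1-ix)$. This identifies $\R$ with
$S^1\setminus\{-1\}$, so that $x=\tan(\theta/2)$ for $z=e^{i\theta}$.
It also identifies the closed upper half-plane, together with
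$\infty$, with the closed unit disc $\disc$. We write $\delta_R$ for
the dilation $x\mapsto Rx$.

For a real vector field $X=\sum X_ne^{in\theta}\de_\theta$, let $T(X)$
be the closure of $\sum X_nL_n$. We abbreviate $T(f\de_x)$ to $T(f)$,
so $T(1)$ generates the translations. Test functions are real unless
stated otherwise. The following facts can be found in
\cite[Section 3.2]{CKLW} and \cite{FH}. The space of smooth vectors
for $L_0$ is invariant under all $T(X)$ and $U(\gamma)$, and $T(X)$ is
essentially self-adjoint on it. Up to a phase we have
$e^{iT(X)}=U(\Exp X)$, and
\begin{equation}\label{cov}
\begin{gathered}
U(\gamma)T(X)U(\gamma)^*=T(\gamma_*X)+c\,r(\gamma,X),\\
r(\gamma,f\de_x)=-\frac1{24\pi}\int f(x)\{\gamma,x\}\,dx,
\end{gathered}
\end{equation}
where $\{\gamma,x\}$ is the Schwarzian derivative. Every unitary
positive energy representation of the Virasoro algebra integrates to a
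projective representation with these properties. (If the spectrum of
$L_0$ is not integral, we use the universal cover of $\Diff(S^1)$.)
For $0\le f\in C_c^\infty(\R)$ we have
\begin{equation}\label{qei}
T(f)\ge-\frac c{12\pi}\int_{f>0}\big((\sqrt f)'\big)^2dx>-\infty .
\end{equation}

A representation $\rho$ of $\A$ is a compatible family of normal
representations $\rho_I$ of the algebras $\A(I)$ on a separable
Hilbert space, and a sector is its unitary equivalence class. The
operators $\rho_I(U(\gamma))$, with $\gamma$ supported in $I$,
determine a projective representation of the universal cover of
$\Diff(S^1)$. On the universal cover of the M\"obius group it lifts
uniquely to a unitary representation, which has values in
$\rho(\A)''$ \cite{DFK}. The rotation generator $L_0^\rho$ is positive
\cite{W}, and the bottom of its spectrum is the {\sl lowest weight} of
$\rho$. By the split property, every representation is a direct
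integral of irreducible ones, and the same holds for the net
restricted to $\R$ \cite[Appendix C]{KLM}.

Let $V=\bigoplus_nV_n\subset H$ be the space of finite energy vectors.
By \cite[Theorem B]{HT2} and \cite[Theorem A]{HT1}, each $V_n$ is
finite dimensional, and $V$ is a simple unitary vertex operator
algebra whose smeared fields generate $\A$. We write
$Y(u,z)=\sum u_{(n)}z^{-n-1}$. Recall that $C_2(V)$ is the span of the
vectors $u_{(-2)}v$, and that $V$ is $C_2$-cofinite if $C_2(V)$ has
finite codimension.

A germ $\alpha$ with $\alpha(0)=0\ne\alpha'(0)$ acts on $V$ by the
usual change of coordinate operator
\begin{equation}\label{coord}
\Lambda(\alpha)=\exp\Big(\sum_{n\ge1}a_nL_n\Big)\alpha'(0)^{L_0}.
\end{equation}
Here $a_n$ is a holomorphic function of the $(n+1)$-jet of $\alpha$
which vanishes for the identity germ. This operator fixes $\Omega$ and
preserves each $V_{\le d}=\bigoplus_{n\le d}V_n$.

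By an {\sl embedding} we mean an injective map $\disc\to\disc$ which
is holomorphic in the interior and is smooth, with non-vanishing
derivative, up to the boundary. Its image may meet $S^1$.

\begin{theorem}[Henriques--Tener]\label{HT}
For embeddings $\alpha,\beta$ with disjoint images there are bounded
operators $Z_{\alpha,\beta}:H\otimes H\to H$ with the following
properties.
\begin{enumerate}
\item[{\rm(a)}] For M\"obius transformations $m_1,m_2$ of $\disc$,
$$Z_{m_1\alpha m_2,\,m_1\beta}
=U(m_1)Z_{\alpha,\beta}(U(m_2)\otimes1).$$
\item[{\rm(b)}] If $\gamma\in\Diff(S^1)$ agrees with $\beta$ on a
neighborhood of $\gamma^{-1}(\bar I)$ in $S^1$, then
$aZ_{\alpha,\beta}=Z_{\alpha,\beta}(1\otimes U(\gamma)^*aU(\gamma))$
for $a\in\A(I)$.
\item[{\rm(c)}] If $\alpha(0)=0$, then for $u,v\in V$,
$$Z_{\alpha,\beta}(u\otimes v)
=Y\big(\Lambda(\beta-\beta(0))v,\beta(0)\big)\Lambda(\alpha)u.$$
\end{enumerate}
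\end{theorem}

This is \cite[Theorem A]{HT2} for two discs. Property (a) is the
composition law, and (b) is the defining property applied to a
boundary interval. Property (c) is the compatibility with point
insertions \cite[Appendix A]{HT2}, from which $Y$ is defined in
\cite{HT1}.

\section{Zhu's finiteness condition and ground states}\label{limit}

Let $\gA_0$ be the union of the algebras $\A(I)$ over the bounded
intervals $I\subset\R$, let $\gA$ be its norm closure, and let
$\tau_t=\Ad e^{itT(1)}$.

\begin{definition}{\rm
A {\sl ground state} of $\A$ is a $\tau$-invariant state on $\gA$,
normal on each local algebra, such that the generator of translations
in its GNS representation is positive.
}\end{definition}

The vacuum state $\omega=\lan\Omega,\cdot\,\Omega\ran$ is a ground
state. In this section we assume that $V$ is not $C_2$-cofinite and
construct another one.

\begin{lemma}\label{perp}
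Let $\phi\in V_N$ be orthogonal to $C_2(V)$. Then $L_n\phi=0$ for
$n=1$ and for $n\ge3$, and $L_2\phi$ is orthogonal to $C_2(V)$. If
$v\in V_{\le d}$, then $Y(v,z)\phi$ has no component of weight less
than $N-d$.
\end{lemma}

\begin{proof}
The space $C_2(V)$ contains $u_{(n)}w$ for all $n\le-2$ and is
invariant under all $u_{(-1)}$ \cite[Section 4.4]{Z}. We have
$L_{-1}w=w_{(-2)}\Omega$ and $L_{-n}=\nu_{(1-n)}$, where $\nu$ is the
conformal vector. The first assertions follow by taking adjoints.

Let $w\in V_k$. By unitarity, $\lan w,Y(v,z)\phi\ran$ is a linear
combination of numbers $\lan u_{(n)}w,\phi\ran$ with $u\in V_j$,
$j\le d$, and $j+k-n-1=N$. If $k<N-d$, then $n\le-2$, so these numbers
vanish.
\end{proof}

Since $C_2(V)$ is graded, there are infinitely many $N$ for which we
can choose a unit vector $\phi_N\in V_N$ orthogonal to $C_2(V)$. For
these $N\ge1$ put $R=\sqrt N$ and
\begin{gather*}
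\xi_N=U(\delta_R)\phi_N,\\
G_N=\frac2R\,U(\delta_R)(L_0-N)U(\delta_R)^*=T(1+x^2/N)-2R .
\end{gather*}
Then $G_N\xi_N=0$. We will use the standard estimate
$\|L_2u\|\le C_0N\|u\|$ for $u\in V_{\le N}$, where $C_0$ depends only
on $c$.

\begin{lemma}\label{dom}
For each bounded interval $I$ there are $\gamma\in\Diff(S^1)$, a
constant $C$, and, for all large $N$, operators $B_N$ on $H$ with
$\|B_N\|\le C$ such that
$$a\xi_N=B_NU(\gamma)^*aU(\gamma)\Omega,\qquad a\in\A(I).$$
Moreover, for every $d$ the space $B_NV_{\le d}$ lies in the spectral
subspace of $G_N$ for $[-2d/R,\infty)$.
\end{lemma}

\begin{proof}
We work in the half-plane. Choose an embedding $\beta$ onto a bounded
region whose boundary contains a neighborhood of $\bar I$ in $\R$, and
choose $\gamma$ as in Theorem \ref{HT} (b). Take $b>0$ such that the
image of $\beta$ lies in $|x|<b/2$, and put
$$\alpha(x)=x-\frac{b^2}{x+2ib}=\frac{(x+ib)^2}{x+2ib}.$$
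On the closed upper half-plane we have ${\rm Im}\,\alpha>0$ and
$|\alpha'-1|\le1/4$, and $\alpha$ has a simple pole at $\infty$. So
$\alpha$ is an embedding. Since $|x+2ib|\le2|x+ib|$, we have
$|\alpha|\ge b/2$, and the images of $\alpha$ and $\beta$ are
disjoint.

For large $N$ there is $y>0$ with $y+b^2/(y+2b)=R$, that is,
$\alpha(iy)=iR$. The embedding $\alpha_N=\delta_R^{-1}\alpha\delta_y$
fixes $i$. Uniformly near $i$ we have
$$\alpha_N(x)=\frac yR\,x-\frac{b^2}{R(yx+2ib)}=x+O(1/N).$$
In the disc coordinate, therefore, $\alpha_N(0)=0$ and
$\alpha_N'(0)=1+O(1/N)$, and the coefficient $a_2$ in (\ref{coord}) is
$O(1/N)$. By Lemma \ref{perp},
$$\eta_N:=\Lambda(\alpha_N)^{-1}\phi_N
=\alpha_N'(0)^{-L_0}e^{-a_2L_2}\phi_N .$$
Thus $\|\eta_N\|\le(1+O(1/N))^Ne^{C_0N|a_2|}$ is bounded.

Define $B_Nv=Z_{\alpha,\beta}(U(\delta_y)\eta_N\otimes v)$. These
operators are uniformly bounded, because $\alpha$ and $\beta$ do not
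depend on $N$. Put $\beta_N=\delta_R^{-1}\beta$. By Theorem \ref{HT}
(a) and (c), for $v\in V$ we have
$$B_Nv=U(\delta_R)\,
Y\big(\Lambda(\beta_N-\beta_N(0))v,\beta_N(0)\big)\phi_N .$$
In particular $B_N\Omega=\xi_N$, and Theorem \ref{HT} (b) gives the
first assertion. The second follows from Lemma \ref{perp}.
\end{proof}

\begin{proposition}\label{exist}
If $V$ is not $C_2$-cofinite, then $\A$ has a ground state different
from $\omega$.
\end{proposition}

\begin{proof}
For a fixed $I$, the vectors $B_N^*\xi_N$ are bounded. By a diagonal
argument we pass to a subsequence along which they converge weakly for
each $I=(-n,n)$. Since
$$\lan\xi_N,a\xi_N\ran
=\lan B_N^*\xi_N,U(\gamma)^*aU(\gamma)\Omega\ran,$$
the limit $\psi(a)=\lim_N\lan\xi_N,a\xi_N\ran$ exists and defines a
locally normal state.

Fix $a\in\gA_0$ and $t\in\R$. The unitaries $e^{itG_N}$ implement
M\"obius transformations converging to the translation by $t$. So for
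large $N$ the operators $e^{itG_N}ae^{-itG_N}$ lie in one local
algebra, and they converge strongly to $\tau_t(a)$. Lemma \ref{dom}
gives $\|e^{itG_N}a\xi_N-\tau_t(a)\xi_N\|\to0$. Hence $\psi$ is
$\tau$-invariant, and
$$\psi(a^*\tau_t(a))=\lim_N\lan a\xi_N,e^{itG_N}a\xi_N\ran .$$
By L\'evy's continuity theorem, the spectral measures $\mu_N$ of $G_N$
in $a\xi_N$ converge weakly to the spectral measure $\mu$ of the GNS
generator in the vector defined by $a$. For $\varepsilon>0$ and any
$d$, Lemma \ref{dom} gives
\begin{align*}
\mu((-\infty,-\varepsilon))
&\le\liminf_N\mu_N((-\infty,-\varepsilon))\\
&\le C^2\,{\rm dist}\big(U(\gamma)^*aU(\gamma)\Omega,V_{\le d}\big)^2.
\end{align*}
Letting $d\to\infty$, we see that $\psi$ is a ground state.

It remains to distinguish $\psi$ from $\omega$. Take
$0\le f\in C_c^\infty(\R)$ with $f\ne0$, and write
$U(\delta_R)^*T(f)U(\delta_R)=T(F\de_\theta)=\sum F_nL_n$. Here
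$F=f\,d\theta/dx$ with $\theta=2\arctan(x/R)$. Then
$$\lan\xi_N,T(f)\xi_N\ran=NF_0
=\frac2\pi\int\frac{f(x)\,dx}{(1+x^2/N)^2}
\longrightarrow\frac2\pi\int f\,dx .$$
We have $|F_n|\le F_0=O(1/N)$. The function $F$ is supported on an arc
of length $O(1/R)$, and its $k$-th derivative is $O(R^{k-1})$.
Parseval's identity and the Cauchy--Schwarz inequality give
$\sum|n||F_n|^2=O(1/N)$ and $\sum|n|^3|F_n|^2=O(1)$. By Lemma
\ref{perp} and the Virasoro relations,
\begin{align*}
\|T(f)\xi_N\|^2={}&N^2F_0^2+2|F_2|^2\|L_2\phi_N\|^2\\
&+\sum_{n\ge1}|F_n|^2\Big(2nN+\frac c{12}(n^3-n)\Big),
\end{align*}
which is bounded. The spectral measures of $T(f)$ in $\xi_N$ converge
weakly to its spectral measure in $\psi$. As their second moments are
bounded, the means converge too. So $T(f)$ has non-zero mean in
$\psi$, whereas its mean in $\omega$ is zero.
\end{proof}

The next lemma holds for every net.

\begin{lemma}\label{pure}
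If $\A$ has a ground state different from $\omega$, then it has one
which is pure and different from $\omega$.
\end{lemma}

\begin{proof}
Let $\pi$, $\Psi$ and $P$ be the GNS representation, vector and
translation generator. The GNS space is separable by local normality.
For $b\in\pi(\gA)'$ and $a\in\gA$, the function
$$\lan b^*\Psi,e^{itP}\pi(a)\Psi\ran
=\lan\pi(a^*)\Psi,e^{-itP}b\Psi\ran$$
extends to a bounded entire function of $t$, so it is constant. Thus
$b\Psi$ is invariant, and $b$ commutes with $e^{itP}$.

Disintegrate over a maximal abelian subalgebra of $\pi(\gA)'$ to get
$\pi_s$, $\Psi_s$ and $P_s$. For almost all $s$, the representation
$\pi_s$ is irreducible and locally normal \cite[Appendix C]{KLM},
$P_s\ge0$, and $P_s\Psi_s=0$. Covariance holds almost everywhere for
rational $t$ and countably many generators of the local algebras, and
it extends by normality and continuity. The given state is therefore
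an average of pure ground states, and they cannot all equal $\omega$.
\end{proof}

\section{Energy bounds in a ground state representation}\label{bounds}

In this section and the next, $\psi$ is any pure ground state. We
denote its GNS triple by $(\pi,H_\psi,\Psi)$ and its translation
generator by $P$. For $a\in\gA_0$ we have the weak limit
\begin{equation}\label{cluster}
\frac1n\sum_{b=n+1}^{2n}\pi(\tau_b(a))\longrightarrow\psi(a)1,
\end{equation}
since every limit point lies in $\pi(\gA)'=\C1$ by locality. The mean
ergodic theorem then gives $\ker P=\C\Psi$.

For $f\in C_c^\infty(\R)$, let $T^\pi(f)$ be the generator of
$\pi(e^{itT(f)})$. Our aim is to bound $T^\pi(f)$ by $P$. Put
$\G=\{g\in C_c^\infty(\R):g>-1\}$ and $g_b=g(\cdot-b)$. For $g\in\G$,
the unitaries
$$w_g(t)=e^{itT(1+g)}e^{-itT(1)}$$
implement compactly supported diffeomorphisms. By Haag duality they
lie in one local algebra as long as $t$ stays bounded. They form a
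$\tau$-cocycle, so $e^{itP_g}=\pi(w_g(t))e^{itP}$ defines a
self-adjoint operator $P_g$. If $\gamma$ is a compactly supported
diffeomorphism of $\R$ with $\gamma_*((1+g)\de_x)=(1+k)\de_x$, then
(\ref{cov}) gives
\begin{equation}\label{conj}
\pi(U(\gamma))P_g\pi(U(\gamma))^*=P_k+c\,r(\gamma,(1+g)\de_x).
\end{equation}

The following proof is modeled on the argument for additivity of the
spectrum in \cite{DHR}.

\begin{lemma}\label{below}
For every $g\in\G$, the operator $P_g$ is bounded below.
\end{lemma}

\begin{proof}
Choose $h\in\G$ with $\int h/(1+h)=-\int g/(1+g)$. This is possible
because $h/(1+h)$ can be any test function with values less than 1.
For large $b$ put $k=g+h_b$. The formula
$\gamma^{-1}(x)=x-\int_{-\infty}^xk/(1+k)$ defines a compactly
supported diffeomorphism with $\gamma_*\de_x=(1+k)\de_x$. The number
$\kappa=c\,r(\gamma,\de_x)$ does not depend on $b$, and (\ref{conj})
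gives $P_{g+h_b}\ge-\kappa$.

By Trotter's formula, $w_g(t)$ is the strong limit of the ordered
products $\prod_{j=0}^{n-1}e^{i(t/n)T(g_{jt/n})}$. Hence locality
gives $w_{g+h_b}(t)=w_g(t)\tau_b(w_h(t))$ for fixed $t$ and large $b$.
By (\ref{cluster}), for every $\xi\in H_\psi$,
$$\frac1n\sum_{b=n+1}^{2n}\lan\xi,e^{itP_{g+h_b}}\xi\ran
\longrightarrow
\lan\xi,e^{itP_g}\xi\ran\lan\Psi,e^{itP_h}\Psi\ran .$$
Let $\mu_\xi$ and $\mu$ be the measures whose Fourier transforms are
the two factors on the right. By L\'evy's theorem, $\mu_\xi*\mu$ is
supported in $[-\kappa,\infty)$. Fixing a point $p$ in the support of
$\mu$, we obtain $P_g\ge-\kappa-p$.
\end{proof}

We write $Q(A)$ for the form domain of a semibounded operator $A$.

\begin{lemma}\label{sum}
Let $g\in\G$ and $0\le h\in C_c^\infty(\R)$. Then $P_{g+h}$ is the
form sum of $P_g$ and $T^\pi(h)$. Moreover $Q(P_g)=Q(P)$, and this
space is a form core for $T^\pi(h)$.
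\end{lemma}

\begin{proof}
The unitaries $(e^{itT(1+g)/n}e^{itT(h)/n})^ne^{-itT(1)}$ lie in one
local algebra and converge strongly to $w_{g+h}(t)$. Applying $\pi$
and using translation covariance, we get
$$(e^{itP_g/n}e^{itT^\pi(h)/n})^n\longrightarrow e^{itP_{g+h}},
\qquad t\in\R .$$
By Lemma \ref{below} and (\ref{qei}), we may add constants so that all
three generators are positive. The matrix coefficients are then
uniformly bounded holomorphic functions on ${\rm Im}\,t>0$, continuous
up to the boundary. The Poisson formula extends the weak convergence
to these $t$.

For positive self-adjoint $A$ and $B$, Kato's theorem \cite{Kato} says
that $(e^{-sA/n}e^{-sB/n})^n$ converges to the semigroup of the form
sum on the closure of $Q(A)\cap Q(B)$, and to zero on the orthogonal
complement. This proves the first assertion. In particular,
$$Q(P_{g+h})=Q(P_g)\cap Q(T^\pi(h)).$$

Apply this to $g-\varepsilon h$ and $\varepsilon h$, with
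$\varepsilon$ small. We get $Q(P_g)\subset Q(T^\pi(h))$, and hence
$Q(P_{g+h})=Q(P_g)$. Any two elements of $\G$ have a common upper
bound, so all $Q(P_g)$ coincide. By (\ref{conj}), the dense subspace
$Q(P)$ of $Q(T^\pi(h))$ is invariant under $e^{isT^\pi(h)}$. It is
therefore a form core.
\end{proof}

\begin{proposition}\label{linear}
Let $I$ be a bounded interval. For $f\in C_c^\infty(I)$, the domain of
$T^\pi(f)$ contains that of $P$, every core for $P$ is a core for
$T^\pi(f)$, and
$$\|T^\pi(f)\xi\|\le C_I\|f\|_{C^2}\|(1+P)\xi\| .$$
\end{proposition}

\begin{proof}
For $h\ge0$, let $q(h)$ be the form of $T^\pi(h)$ restricted to the
Hilbert space $Q(P)$. It is bounded by the closed graph theorem, and
it is additive in $h$ by Lemma \ref{sum}. So $q$ extends linearly to
$C_c^\infty(\R)$.

Fix a test function $h\ge0$ equal to 2 near $\bar I$. If
$f\in C_c^\infty(I)$ and $\|f\|_{C^1}\le1$, then (\ref{qei}) bounds
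$q(h)\pm q(f)$ from below by a constant independent of $f$. Thus the
norm of $q(f)$ on $Q(P)$ is at most a constant times $\|f\|_{C^1}$.
Translation covariance now gives $i[P,q(f)]=-q(f')$. By the commutator
theorem \cite[Theorem X.36]{RS}, $q(f)$ defines an operator on the
domain of $P$ which satisfies the stated bound and is essentially
self-adjoint on every core for $P$.

If $f\ge0$, this operator is a restriction of $T^\pi(f)$, because
$Q(P)$ is a form core. In general write $f=h_1-h_2$ with $h_j\ge0$. We
have $T(f)\supset T(h_1)-T(h_2)$, since the right side is symmetric
and agrees with $T(f)$ on a core. The same inclusion holds for
$T^\pi$, since on each local algebra $\pi$ is unitarily equivalent to
the vacuum representation.
\end{proof}

\section{Ground states and continuous families of sectors}
\label{sectors}

By positivity of $P$ and additivity, the Reeh--Schlieder argument
shows that $\Psi$ is cyclic for every $\pi(\A(I))$. Let $M_s$ be the
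von Neumann algebra generated by the $\pi(\A(I))$ with
$I\subset(s,\infty)$. By Borchers' theorem, $M_1\subset M_0$ is a
standard half-sided modular inclusion. By \cite[Section 1]{GLW} there
is a local M\"obius covariant net $\B$ on $H_\psi$, with vacuum $\Psi$
and translation generator $P$, such that
$$\B((s,t))=M_s\cap M_t'\supset\pi(\A((s,t))).$$
Let $W$ be its M\"obius representation, $K$ its conformal Hamiltonian,
and $\D$ the space of smooth vectors for $K$, equivalently for $W$.
Then $\ker K=\C\Psi$, the space $\D$ is a core for $P$, and
$P(1+K)^{-1}$ is bounded. The map $\pi$ intertwines the translations
of $\A$ and $\B$, but in general not the other M\"obius
transformations. We now determine how $T^\pi$ transforms under $W$.

\begin{lemma}\label{vector}
There are $E\in\R$ and continuous M\"obius equivariant linear maps
$j_1,j_2$ from smooth functions on $S^1$ to $H_\psi$, and $\vartheta$
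from vector fields on $S^1$ to $H_\psi$, such that
$$T^\pi(f)\Psi=E\Big(\int f\,dx\Big)\Psi+j_1(f)+j_2(f')
+\vartheta(f\de_x),\qquad f\in C_c^\infty(\R).$$
The maps $j_k$ vanish on constants and have values in the part of $W$
of lowest weight $1$. The map $\vartheta$ vanishes on M\"obius vector
fields and has values in the part of lowest weight $2$.
\end{lemma}

\begin{proof}
The component along $\Psi$ is a translation invariant distribution in
$f$, which gives the first term.

If $f$ is supported in $I$, then $T^\pi(f)\Psi$ lies in the real
subspace $S(I)=\overline{\B(I)_{\rm sa}\Psi}$. Choose orthonormal
bases of the lowest weight spaces of $W$ which are fixed by the
modular conjugation of the upper half-circle. They decompose
$\Psi^\perp$ into irreducible representations of lowest weights
$d\ge1$. By the Bisognano--Wichmann property, all the subspaces $S(I)$
decompose accordingly.

A summand of lowest weight $d$ is the one-particle space of the
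$(d-1)$-th derivative of the $U(1)$-current \cite[Section 2]{GLW}.
That is, it can be identified with $L^2(\R_+,p^{2d-1}dp)$ in such a
way that its part of $S(I)$ is the closure of the Fourier transforms
$\hat g$ of real $g\in C_c^\infty(I)$. The map $g\mapsto\hat g$
extends to a continuous M\"obius equivariant map on the tensor fields
$g\,(\de_x)^{d-1}$ on $S^1$, and it kills polynomials of degree at
most $2d-2$. On functions supported in a bounded interval, the norm of
$\hat g$ is equivalent to the Sobolev norm of $g$ of order $d-1/2$.

The component of $T^\pi(f)\Psi$ in this summand is therefore
$\widehat{Df}$ for a unique real $L^2$-function $Df$, supported in the
convex hull of the support of $f$. The map $D$ is linear and
continuous by Proposition \ref{linear}, and it commutes with
translations. So it is convolution with a distribution supported at
the origin, that is, a real differential operator with constant
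coefficients. Suppose $D\ne0$ has order $n$. Apply Proposition
\ref{linear} to $f(x)=\chi(x)\cos kx$, with $\chi$ a fixed test
function, and let $k\to\infty$. We get $n+d-1/2\le2$. Thus either
$d=1$ and $Df=af+bf'$, or $d=2$ and $Df=af$.

For real $a,b$ we have
$\|a\hat f+b\widehat{f'}\|^2=a^2\|\hat f\|^2+b^2\|\widehat{f'}\|^2$.
Hence each of the three families of coefficients is square summable.
Summing over the summands defines $j_1$, $j_2$ and $\vartheta$.
\end{proof}

We next turn these vectors into operators. For an interval
$I\subset S^1$, let $\B_\infty(I)$ consist of the operators which are
localized in a relatively compact subinterval of $I$ and are norm
smooth under $\Ad W$. This $*$-algebra preserves $\D$ and is strongly
dense in $\B(I)$. Let $\F(I)$ be the real vector space of symmetric
operators with domain $\D$ which commute with $\B_\infty(I')$. It
contains $T^\pi(f)|_\D$ if $f\in C_c^\infty(\R)$ is supported in $I$.
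The closure of any $F\in\F(I)$ is affiliated with $\B(I)$, and
\begin{equation}\label{weak}
\lan F\xi,b\eta\ran=\lan b^*\xi,F\eta\ran,
\qquad\xi,\eta\in\D,\quad b\in\B(I').
\end{equation}
By truncating a polar decomposition, we see that this also holds for
$b\in\F(I')$. Taking $\eta=\Psi$ shows that an element $F$ of $\F(I)$
is determined by $F\Psi$.

\begin{lemma}\label{fields}
There are M\"obius covariant fields $J^1(f)$, $J^2(f)$ and $\Theta(X)$
on $S^1$, with invariant domain $\D$, which map $\Psi$ to $j_1(f)$,
$j_2(f)$ and $\vartheta(X)$. They belong to $\F(I)$ if the argument is
supported in $I$. The norms of their products with $(1+K)^{-1}$ are
bounded by a constant times the $C^3$-norm of the argument. On $\D$ we
have
\begin{equation}\label{decomp}
T^\pi(f)=\Theta(f\de_x)+J^1(f)+J^2(f')+E\int f\,dx,
\qquad f\in C_c^\infty(\R).
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ be bounded, let $f\in C_c^\infty(I)$, and let $m$ be a
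M\"obius transformation with $m(\bar I)\subset\R$. The operator
$W(m)^*T^\pi((m'f)\circ m^{-1})W(m)$ belongs to $\F(I)$. After we
subtract the scalar $E\int(m')^2f$, it maps $\Psi$ to
$$j_1(m'f)+j_2(f'+fm''/m')+\vartheta(f\de_x).$$
Comparing $m(x)=2x$ with $m(x)=x$, we find $j_1(f)\in\F(I)\Psi$ for
all such $f$. Next take $m(x)=-1/(x-s)$ with $s\notin\bar I$. This
gives $j_2(f/(x-s))\in\F(I)\Psi$ for all $f$, hence
$j_2(f)\in\F(I)\Psi$ for all $f$. Then also
$\vartheta(f\de_x)\in\F(I)\Psi$. This defines the three operators, and
Proposition \ref{linear} gives the bound.

Conjugation by $W$ defines them for all intervals of $S^1$. Since
elements of $\F(I)$ are determined by their values on $\Psi$, these
definitions are linear, consistent and covariant, and (\ref{decomp})
holds. A partition of unity extends them to arbitrary arguments.
Rotation covariance and the bound show that they preserve $\D$.
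\end{proof}

We extend the fields complex linearly, and put
$\Theta_n=\Theta(e^{in\theta}\de_\theta)$ and
$J^k_n=J^k(e^{in\theta})$. These operators lower the eigenvalue of $K$
by $n$.

\begin{lemma}\label{vir}
The operators $\Theta_{-1}$, $\Theta_0=K$ and $\Theta_1$ are the
generators of $W$, and $J^1_0=0$. There is $c'\ge0$ such that
\begin{align*}
[\Theta_m,\Theta_n]&=(m-n)\Theta_{m+n}
+\frac{c'}{12}(m^3-m)\delta_{m+n,0},\\
[\Theta_m,J^k_n]&=-nJ^k_{m+n}.
\end{align*}
If $J^1_{-1}\Psi\ne0$, then $c'\ge1$.
\end{lemma}

\begin{proof}
Let $I$ be bounded, let $a\in\A(I)$, and take $f\in C_c^\infty(\R)$
equal to 1 near $\bar I$. For small $s$, the unitaries
$e^{isT^\pi(f)}$ and $e^{isP}$ have the same adjoint action on
$\pi(a)$. Differentiating, we get for $\xi\in\D$
$$\lan T^\pi(f)\xi,\pi(a)\Psi\ran-\lan\pi(a)^*\xi,T^\pi(f)\Psi\ran
=\lan P\xi,\pi(a)\Psi\ran .$$
Put $F=\Theta(\de_x)+J^1(1)$. Then $F\Psi=0$, and
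$F-T^\pi(f)\in\F(I')$ by (\ref{decomp}). By (\ref{weak}) we may
replace $T^\pi(f)$ by $F$ above, so $F=P$ on $\D$. Conjugation by
$W(\delta_2)$ gives $2\Theta(\de_x)+J^1(1)=2P$. Hence $J^1(1)=0$ and
$\Theta(\de_x)=P$. The conjugates of $\de_x$ span the M\"obius Lie
algebra, so the first assertion follows.

The relations are a version of the L\"uscher--Mack theorem \cite{M},
and we include the argument. The matrix coefficients of the
commutators of our fields are distributions of uniformly bounded
order, supported on the diagonal by (\ref{weak}). So
$\sum\Theta_nz^{-n-2}$ and $\sum J_n^kz^{-n-1}$ are mutually local
fields on the finite energy vectors. They are translation covariant
for $\Theta_{-1}$ and have no singular part on $\Psi$. By the
existence theorem \cite[Theorem 4.5]{Kac}, they make the space which
they generate from $\Psi$ into a vertex algebra.

Let $v$ be $\Theta_{-2}\Psi$ or $J^k_{-1}\Psi$, of weight $d=2$ or
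$1$. We have $\Theta_1v=0$ by M\"obius covariance. For $n\ge2$, the
vector $\Theta_nv$ has weight $d-n$, so it vanishes unless $n=d=2$, in
which case it is a multiple $(c'/2)\Psi$. The commutator formula for
vertex algebras now gives both relations on $\Psi$. Smear a relation
with two real test functions supported in one interval $I$. The
difference of its two sides, multiplied by $i$, lies in $\F(I)$ and
kills $\Psi$, so it is zero. A fine partition of unity gives the
relations on $\D$ in general.

Finally, suppose $J^1_{-1}\Psi\ne0$, and let $J$ be a real multiple of
$J^1$ for which $v=J_{-1}\Psi$ has norm 1. In the vertex algebra we
have $J_1v=\Psi$, and $J_0v=0$ by skew-symmetry. So the $J_n$ satisfy
the Heisenberg relations there, and $\|J_{-1}v\|^2=2$. We also have
$\lan\Theta_{-2}\Psi,J_{-1}v\ran=1$ and $\|\Theta_{-2}\Psi\|^2=c'/2$.
The Cauchy--Schwarz inequality gives $c'\ge1$.
\end{proof}

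The operators $\Theta_n$ thus integrate to a projective representation
of $\Diff(S^1)$ extending $W$, which we again denote by $W$. It
preserves $\D$ and satisfies (\ref{cov}) with $\Theta,c'$ in place of
$T,c$. Integrating the second relation along one-parameter groups
gives
\begin{equation}\label{primary}
W(\gamma)J^k(f)W(\gamma)^*=J^k(f\circ\gamma^{-1}).
\end{equation}
If $\gamma$ has compact support in an interval $I$, then
$W(\gamma)\in\B(I)$. Indeed, this holds for the exponentials of vector
fields supported in $I$, and these generate the group of such $\gamma$
because that group is simple.

\begin{proposition}\label{wrap}
For every $\ell>0$ there is a representation $\rho$ of $\A$ on
$H_\psi$ with $L_0^\rho=K+h_\ell$, where
$$h_\ell=\frac{c-c'}{24}+2\pi E\ell^2 .$$
Moreover, $\|J^1_{-1}\Psi\|^2=4\pi E$.
\end{proposition}

\begin{proof}
Consider the covering $\R\to S^1$ given by $x\mapsto e^{ix/\ell}$. For
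an interval $I\subset S^1$, choose a lift $\tilde I\subset\R$. Regard
$\tilde I$ as an interval of $S^1$ through our fixed identification,
and choose $\gamma\in\Diff(S^1)$ which agrees with the covering near
the closure of $\tilde I$. Put
$$\rho_I(a)=W(\gamma)\,\pi\big(U(\gamma)^*aU(\gamma)\big)\,
W(\gamma)^*,\qquad a\in\A(I).$$
Two choices of $\gamma$ differ by a diffeomorphism with compact
support in $\tilde I'$. Its images under $U$ and $W$ commute with
$\A(\tilde I)$ and $\B(\tilde I)$, respectively, so $\rho_I$ does not
depend on $\gamma$. It does not depend on the lift either, because
$\pi$ intertwines the translations. Hence the $\rho_I$ are compatible
and form a representation of $\A$.

Let $X=\chi\de_\theta$ be supported in $I$, and put
$\chi_0=\frac1{2\pi}\int\chi\,d\theta$. Then $X=\gamma_*(f\de_x)$ with
$f(x)=\ell\chi(x/\ell)$ on $\tilde I$, and
$\int f\,dx=2\pi\ell^2\chi_0$. On $\tilde I$ we have
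$\gamma(x)=\tan(x/2\ell)$, whose Schwarzian is $1/(2\ell^2)$. Thus
$r(\gamma,f\de_x)=-\chi_0/24$. By (\ref{cov}), (\ref{decomp}) and
(\ref{primary}), on the core $\D$ we have
$$\rho_I(T(X))=\Theta(X)+\ell J^1(\chi)+J^2(\chi')+h_\ell\chi_0 .$$
The right side makes sense for all $\chi$, and its modes are
$$\tilde L_n=\Theta_n+\ell J^1_n+inJ^2_n+h_\ell\delta_{n,0}.$$
Apply $\rho_I$ to (\ref{cov}) for a one-parameter group supported in
$I$, and differentiate weakly on $\D$. This gives the Virasoro
relation with central charge $c$ for two vector fields supported in
$I$. A fine partition of unity gives it for the $\tilde L_n$. They
integrate to a projective representation which agrees with that of
$\rho$ on local exponentials, and hence everywhere. Since $J_0^1=0$,
we conclude that $L_0^\rho=\tilde L_0=K+h_\ell$.

Finally, $\tilde L_1\Psi=0$, so
$$\|\ell J^1_{-1}\Psi-iJ^2_{-1}\Psi\|^2
=\|\tilde L_{-1}\Psi\|^2=2h_\ell .$$
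Comparing the coefficients of $\ell^2$ gives the last assertion.
\end{proof}

\begin{theorem}\label{continuum}
If $\A$ has a ground state different from $\omega$, then every real
$h>(c-1)/24$ is the lowest weight of an irreducible sector of $\A$.
\end{theorem}

\begin{proof}
By Lemma \ref{pure}, we may take $\psi\ne\omega$ pure. We claim that
$E>0$. Otherwise Proposition \ref{wrap} gives $E=0$ and
$J^1_{-1}\Psi=0$. The latter means that all the coefficients defining
$j_1$ vanish, so $J^1=0$. Let $I$ be bounded, let $a\in\A(I)$, and put
$a_s=\Ad U(\delta_{e^s})(a)$. Take a test function with $f(x)=x$ near
$\bar I$. Then $F=\Theta(x\de_x)+J^2(1)$ kills $\Psi$, and
$F-T^\pi(f)\in\F(I')$. By (\ref{weak}),
$$\frac d{ds}\psi(a_s)\Big|_{s=0}
=i\lan T^\pi(f)\Psi,\pi(a)\Psi\ran
-i\lan\pi(a)^*\Psi,T^\pi(f)\Psi\ran=0 .$$
As $a$ is arbitrary, $\psi$ is dilation invariant. We now argue as in
\cite{R}. As $s\to-\infty$, the operators $a_s$ stay in one local
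algebra, and $a_s\Omega\to\omega(a)\Omega$ weakly. Since $\Omega$ is
separating for that algebra, $a_s\to\omega(a)1$ weakly. Local
normality gives $\psi(a)=\omega(a)$, a contradiction.

So $E>0$, and $c'\ge1$ by Proposition \ref{wrap} and Lemma \ref{vir}.
Every $h>(c-1)/24$ is therefore equal to $h_\ell$ for some $\ell>0$.
Decompose the corresponding $\rho$ into irreducible representations
$\rho_s$. The M\"obius representation lies in $\rho(\A)''$, so it
decomposes as well. For almost all $s$ we have $L_0^{\rho_s}\ge h$ and
$L_0^{\rho_s}\Psi_s=h\Psi_s$. Any such $\rho_s$ with $\Psi_s\ne0$ has
lowest weight $h$.
\end{proof}

\begin{remark}{\rm
The formula for $\tilde L_n$ has the form of the realization of
Virasoro algebras inside the $U(1)$-current algebra, used by Buchholz
and Schulz-Mirbach \cite{BS}. The content of this section is that
every pure ground state of every net produces such a realization. For
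$c=1$ the range of $h$ in Theorem \ref{continuum} consists of all
positive numbers. We do not claim that it is optimal for $c>1$.
}\end{remark}

\section{Complete rationality and the moonshine net}\label{final}

A vertex operator algebra is {\sl strongly rational} if it is simple,
self-contragredient, of CFT type, rational and $C_2$-cofinite. A
simple unitary one always has the first three properties. We use the
following three results.

\begin{enumerate}
\item[(A)] A simple unitary $C_2$-cofinite vertex operator algebra is
rational \cite[Theorem 1]{DRXZ}.
\item[(B)] A unitary strongly rational vertex operator algebra is
strongly local, and the net generated by its fields is completely
rational. Its simple modules are unitarizable, and passing to Hilbert
space completions gives a braided unitary tensor equivalence from its
module category onto the category of finite index representations of
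the net \cite{OA}.
\item[(C)] A strongly rational holomorphic vertex operator algebra of
central charge 24 with $V_1=0$ is isomorphic to $V^\natural$
\cite[Theorem 1.1]{U}.
\end{enumerate}

\begin{theorem}\label{main}
Let $\A$ be a local conformal net with central charge $c$ and vertex
operator algebra $V$. The following conditions are equivalent.
\begin{enumerate}
\item[{\rm(1)}] The net $\A$ is completely rational.
\item[{\rm(2)}] It has at most countably many irreducible sectors.
\item[{\rm(3)}] Some real $h>(c-1)/24$ is not the lowest weight of any
irreducible sector.
\item[{\rm(4)}] The vacuum is the only ground state.
\item[{\rm(5)}] The vertex operator algebra $V$ is $C_2$-cofinite.
\item[{\rm(6)}] The vertex operator algebra $V$ is strongly rational.
\end{enumerate}
In this case the irreducible sectors of $\A$ are the completions of
the simple $V$-modules, and the two braided tensor categories are
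equivalent.
\end{theorem}

\begin{proof}
A completely rational net has finitely many irreducible sectors, all
of finite index \cite{KLM}. So (1) implies (2), which clearly implies
(3). Theorem \ref{continuum} shows that (3) implies (4), and
Proposition \ref{exist} shows that (4) implies (5). By (A), (5)
implies (6). Since the fields of $V$ generate $\A$, statement (B)
shows that (6) implies (1), and it also gives the last assertion.
\end{proof}

\begin{remark}{\rm
For $c<1$, condition (3) holds simply because lowest weights are not
negative. This agrees with the complete rationality of all nets with
$c<1$, proved in \cite{KL1}.
}\end{remark}

We can now prove the conjecture of \cite[page 625]{GF}.

\begin{corollary}\label{modular}
Let $\A$ be completely rational, and let $S$ be the unitary matrix
defined by the braiding of its irreducible sectors. The characters
$\chi_\lambda(\tau)=\Tr\,e^{2\pi i\tau(L_0^\lambda-c/24)}$ converge
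for ${\rm Im}\,\tau>0$, and
$$\chi_\lambda(-1/\tau)=\sum_\mu S_{\lambda\mu}\chi_\mu(\tau).$$
\end{corollary}

\begin{proof}
By Theorem \ref{main}, the $\chi_\lambda$ are the characters of the
simple modules of a strongly rational vertex operator algebra. They
converge and transform linearly by \cite{Z}. By \cite{Hu}, the
transformation matrix is proportional to the matrix of traces of
double braidings, so it is $\kappa S$ for a scalar $\kappa$.
(Conventions on conjugation play no role, since
$\chi_\lambda=\chi_{\bar\lambda}$.) As $S^2$ is the conjugation
matrix, applying the transformation twice gives $\kappa^2=1$. The
vacuum row of $S$ is positive, so evaluation at $\tau=i$ gives
$\kappa=1$.
\end{proof}

Call a net {\sl holomorphic} if the vacuum is its only irreducible
sector. By Theorem \ref{main} and \cite{KLM}, this agrees with the
definition in \cite{KL}.

\begin{theorem}\label{moon}
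Let $\A$ be a holomorphic local conformal net of central charge $24$
with $\ker(L_0-1)=0$. Then $\A$ is isomorphic to the moonshine net
$\A^\natural$. In particular $\A$ is framed, its vacuum character is
the $J$-function, and its automorphism group is the Monster.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, $V$ is strongly rational and has only one
simple module. Since $V_1=0$, statement (C) gives $V\cong V^\natural$.
The isomorphism class of the net generated by a strongly local vertex
operator algebra does not depend on the unitary structure
\cite[Theorem 6.8]{CKLW}. Hence any two nets satisfying the hypotheses
are isomorphic. By \cite{KL}, the net $\A^\natural$ satisfies them and
has the stated properties.
\end{proof}

\begin{corollary}
Up to isomorphism there are exactly $1$, $2$ and $71$ holomorphic
local conformal nets of central charge $8$, $16$ and $24$,
respectively.
\end{corollary}

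\begin{proof}
These are the numbers of strongly rational holomorphic vertex operator
algebras. This is shown in \cite{DM} for $c=8,16$. For $c=24$ there
are 70 with $V_1\ne0$ (see \cite{MS} and the references there), and
one with $V_1=0$ by (C). All of them are unitary \cite{CKLW,CGGH}, so
they generate holomorphic nets by (B). These nets are mutually
non-isomorphic by \cite[Theorem 9.2]{CKLW}. By Theorem \ref{main}
there are no others.
\end{proof}

\end{document}
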